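\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}\newcommand{\KK}{\mathcal K}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\UU}{\mathcal U}\newcommand{\MM}{\mathcal M}
\newcommand{\jj}{\mathfrak j}\newcommand{\pp}{\mathfrak p}
\newcommand{\e}{\varepsilon}\newcommand{\one}{\mathbf 1}\newcommand{\ac}{\mathrm{ac}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}\newcommand{\SO}{\mathrm{SO}(2)}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title[Asymptotic velocity at every phase]{Asymptotic velocity at every phase for one-dimensional quasiperiodic Schr\"odinger operators}
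\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a one-frequency quasiperiodic Schr\"odinger operator with a $C^s$ potential, $s>1$, has an asymptotic velocity on the whole space $\ell^2(\Z)$, for every irrational frequency and every phase. The convergence is uniform in the phase, and the kernel of the limit is exactly the singular subspace. No reducibility, smallness or arithmetic condition is imposed. Both the exponent and the number of frequencies are sharp: the asymptotic velocity can fail to exist at some phase for a one-frequency potential lying in every $C^s$ with $s<1$, and for a $C^\infty$ potential with two or more frequencies.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Ballistic motion and asymptotic velocity}
Let $H$ be a bounded discrete Schr\"odinger operator on $\ell^2(\Z)$. The position and current operators are $(X\psi)(n)=n\psi(n)$ and $(A\psi)(n)=i(\psi(n+1)-\psi(n-1))$. The mean velocity up to time $T$ is
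\begin{equation}\label{QT}
Q_T=\frac1T\int_0^Te^{itH}Ae^{-itH}\,dt=\frac1T\left(e^{iTH}Xe^{-iTH}-X\right).
\end{equation}
Its strong limit as $T\to+\infty$, when there is one, is the \emph{asymptotic velocity}. One speaks of \emph{strong ballistic transport} on a subspace if the limit exists and is injective there. The most complete link between transport and spectral type would be:
\begin{equation}\label{goal}
Q_T\text{ converges strongly on }\ell^2(\Z),\text{ and the kernel of the limit is }\ell^2_{\ac}(H)^\perp.
\end{equation}

For general $H$, pure point spectrum forces zero velocity \cite{Si90}. Absolutely continuous spectrum gives ballistic lower bounds after time averaging \cite{La}, and Chen and Li \cite{CL} recently removed the averaging. Such bounds do not give a limit in \eqref{QT}. The limit is known to exist for periodic operators \cite{AsK,DLY} and for some limit-periodic ones \cite{Fi}; see the survey \cite{DMY}.

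\subsection{Quasiperiodic operators}
Let $v\in C(\T^d;\R)$, let $1,\alpha_1,\dots,\alpha_d$ be rationally independent, and put
$$
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n),\qquad x\in\T^d.
$$
Write $Q_T(x)$ for the corresponding operator \eqref{QT}. Kachkovskiy \cite{Ka} proved phase-averaged convergence in reducible regimes. Zhao \cite{Zh} obtained ballistic bounds for small analytic $v$, and Zhang and Zhao \cite{ZZ} computed transport exponents for analytic one-frequency operators with purely absolutely continuous spectrum.

Our starting point is the theorem of Ge and Kachkovskiy \cite{GK}, which holds at every phase. For $v\in C^s$, $s>d$, they exhaust the set of $C^s$-reducible energies by sets $\KK$ for which $\one_\KK(H_x)Q_T(x)\one_\KK(H_x)$ converges. They treat a given set $\KK$ at once when $s>5d/2$ and the conjugacies satisfy an integral bound.

We determine when the full statement \eqref{goal} holds at every phase. For $d=1$ it holds in the entire regularity range $s>1$ of \cite{GK}, with no further hypothesis (Theorem \ref{main}). It can fail for $d=1$, $s<1$, and for $d\ge2$, $s=\infty$ (Theorem \ref{counter}). Our methods leave open the endpoint $d=s=1$. The frequencies in the counterexamples are constructed along with the potential, so the Diophantine case of $d\ge2$ also remains open.

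\subsection{Outline of the approach}
The Lyapunov exponent at complex energies defines a speed $g(E)$ at \emph{every} real $E$. In Section 3 we show that the only possible obstruction to \eqref{goal} is singular spectrum of $H_x$ on the set $\{g>0\}$. The lower bound on the velocity used there is a sharp form of the sojourn time argument of Guarneri, Combes and Last \cite{La}.

The main difficulty is to exclude this obstruction. It lives on a null set of energies, so Lebesgue-almost everywhere statements say nothing about it. In Section 4 we prove that near \emph{each} energy with $g>0$, and for each phase, a definite fraction of the spectral measure is absolutely continuous at arbitrarily small scales. We rescale at a typical point, as in Avila--Krikorian \cite{AK}, and average as in Avila--Last--Simon \cite{ALS}. We then follow the elliptic fixed points of transfer matrices, an idea from the rotations reducibility theorems \cite{AFK,ArF}, which concern analytic or highly differentiable cocycles.

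The counterexamples of Section 5 are limits of periodic operators, built by slow deformations in the spirit of Avila \cite{Av}. A slow sweep of the energy through a resonance (a Landau--Zener crossing) lets a very small perturbation open gaps of fixed relative size. We open them on a thin set of phases only. This concentrates one spectral measure on a null set while keeping the speed bounded below.

\section{Preliminaries and statements of the results}
\subsection{Schr\"odinger cocycles and frames}
Put
$$
S(x,z)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad P=Je_1e_1^T,\quad R(\theta)=e^{\theta J},
$$
and $S_n(x,z)=S(x+(n-1)\alpha,z)\cdots S(x,z)$. Let $\pp$ be the space of traceless symmetric matrices. For $Y\in\pp$ one has $R(-\theta)YR(\theta)=YR(2\theta)$. For $B\in\SL$ set $b=B^Te_1$ and $\varphi(B)=|b|^2/2$. Then
\begin{equation}\label{P}
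S(x,z+t)=S(x,z)(I+tP),\qquad B^{-1}PB=Jbb^T=\varphi(B)J+Y,
\end{equation}
where $Y\in\pp$ and $\|Y\|=\varphi(B)$. For real $E$ we use the Gram matrix
$$
K_n(x,E)=\sum_{k=0}^{n-1}S_k^Te_1e_1^TS_k,\qquad JK_n=\sum_{k=0}^{n-1}S_k^{-1}PS_k .
$$

We realize the hyperbolic plane as $\HH=\{BJB^{-1}\}=\{JK:K>0,\ \det K=1\}$. The group $\SL$ acts by $F\cdot\zeta=F\zeta F^{-1}$, preserving the metric $d(B\cdot J,B'\cdot J)=\log\|B^{-1}B'\|$. The \emph{frame} of $\zeta\in\HH$ is the upper triangular $B\in\SL$ with positive diagonal and $B\cdot J=\zeta$. An elliptic matrix has the form $F=\cos\theta\,I+\sin\theta\,\zeta$, where $\zeta\in\HH$ is its fixed point. Normalizing the traceless part gives the following fact.
\begin{itemize}
\item[(E)] Let $|\sin\theta|\ge\kappa$, let $B$ be the frame of $\zeta$, and let $F'\in\SL$ satisfy $\|B^{-1}(F'-F)B\|\le\eta\le c\kappa$. Then $F'$ is elliptic, $|\sin\theta'-\sin\theta|\le C\eta$, and $d(\zeta',\zeta)\le C\eta/\kappa$.
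\end{itemize}

For a sequence $u$ write $U(n)=(u(n),u(n-1))^T$. The \emph{current} $\jj(U)=2\im(\overline{U_1}U_2)$ is $\SL$-invariant, and $\<u,Au\>=\sum_n\jj(U(n))$. If $\jj(U)=1$, then $B=\sqrt2(\re U,\im U)$ lies in $\SL$ and $\varphi(B)=|U_1|^2$.

\subsection{The speed function}
Let $L$ be the Lyapunov exponent, and let $N$ denote both the density of states measure and its distribution function. Since $L$ is positive and harmonic in the upper half-plane, $L(E+i\e)/\e$ increases as $\e\downarrow0$. Define
$$
\Phi(E)=\lim_{\e\downarrow0}\frac{L(E+i\e)}\e\in(0,\infty],\qquad g=\frac1\Phi,\qquad \ZZ=\{E:g(E)>0\}.
$$
The function $g$ is upper semicontinuous, and $\ZZ\subset\{L=0\}$. Put $n_E(r)=N([E-r,E+r])$. If $L(E)=0$, the Thouless formula gives
$$
\frac{L(E+i\e)}\e=\int_0^\infty\frac{n_E(\e t)}{\e t}\,\frac{dt}{1+t^2}.
$$
Hence $\ZZ$ differs from $\{L=0\}$ by a null set, and $g=1/(\pi N')$ almost everywhere on $\ZZ$. Moreover, for every $E\in\ZZ$,
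\begin{equation}\label{dos}
n_E(r)\le3\Phi(E)r\ \text{ for all }r,\qquad n_E(r)\ge c\,\Phi(E)r\ \text{ for small }r.
\end{equation}
The first bound comes from the range $t\ge1$. It shows that $t\notin[1/12,12]$ contributes at most $\Phi(E)/2$, which gives the second.

\subsection{Weyl solutions}
For $z=E+i\e$, $\e>0$, let $u_\pm$ solve $H_xu=zu$ and decay at $\pm\infty$. Green's identity reads
\begin{equation}\label{green}
\jj(U_+(0))=2\e\sum_{n\ge0}|u_+(n)|^2,\qquad \jj(U_-(0))=-2\e\sum_{n<0}|u_-(n)|^2 .
\end{equation}
The functions $m_\pm(x,z)=u_\pm(-1)/u_\pm(0)$ are continuous in $x$, and $\int\log|m_\pm|\,dx=\pm L(z)$. Let $\mu_x$ be the sum of the spectral measures of $\delta_0$ and $\delta_{-1}$. Expressing the resolvent through $u_\pm$ and using \eqref{green}, we get, with $U_\pm=U_\pm(0)$,
\begin{equation}\label{imF}
\im\int\frac{d\mu_x(t)}{t-z}=\frac{|U_-|^2|\jj(U_+)|+|U_+|^2|\jj(U_-)|}{2|\det(U_+,U_-)|^2}.
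\end{equation}

We use two classical theorems. By Last--Simon \cite{LS} and Kotani theory, $\{L=0\}$ is an essential support of $\mu_{x,\ac}$ for every $x$. By Kotani theory \cite{Si83}, for almost every $x$ the boundary values satisfy $m_-=\overline{m_+}\notin\R$ almost everywhere on this set. The next lemma is close to results of \cite{Re,PR}.

\begin{lemma}\label{cont}
The last identity holds for every $x$. If $x_k\to x$, then $m_+(x_k,\cdot+i0)\to m_+(x,\cdot+i0)$ in measure on $\ZZ$.
\end{lemma}
\begin{proof}
The functions $r_\pm=(m_\pm\mp i)/(m_\pm\pm i)$ are analytic in $z$, bounded by $1$, and continuous in $x$. So the boundary values of $r_+$, $r_-$ and $r_+r_-$ are weak-$*$ continuous in $x$. The identity $r_-=\overline{r_+}$ on $\ZZ$ therefore extends to all $x$. The values $m_\pm$ are non-real almost everywhere, since $m_+-m_-\not\equiv0$. Finally $|r_+|^2=r_+r_-$ on $\ZZ$, so $r_+$ is norm continuous in $L^2(\ZZ)$.
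\end{proof}

For almost every $E\in\ZZ$, let $u(n;x,E)$ be the boundary value of $u_+$, normalized by $\jj=1$ and $u(0)>0$. Put
$$
(\UU_x^+f)(n)=(2\pi)^{-1/2}\int_\ZZ f(E)u(n;x,E)\,dE,
$$
and define $\UU_x^-$ with $\bar u$ in place of $u$. The Green's function at $E+i0$ equals $i\bar u(m)u(n)$ for $m\le n$. By Stone's formula, $\UU_x^\pm$ are isometries from $L^2(\ZZ)$ that intertwine multiplication by $E$ with $H_x$, and $\ell^2_{\ac}(H_x)=\Ran\UU_x^+\oplus\Ran\UU_x^-$. Define
\begin{equation}\label{Q}
Q(x)=\UU_x^+g\,(\UU_x^+)^*-\UU_x^-g\,(\UU_x^-)^* .
\end{equation}

\subsection{Statements of the results}
\begin{theorem}\label{main}
Let $d=1$, $\alpha\notin\mathbb Q$, and $v\in C^s(\T;\R)$ with $s>1$. Then for every $\psi\in\ell^2(\Z)$,
$$
\lim_{T\to+\infty}\ \sup_{x\in\T}\|Q_T(x)\psi-Q(x)\psi\|=0 .
$$
For every $x\in\T$ one has $\ell^2_{\ac}(H_x)=\Ran\one_\ZZ(H_x)$. In particular,
$$
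|Q(x)|=g(H_x),\qquad \ker Q(x)=\ell^2_{\ac}(H_x)^\perp .
$$
\end{theorem}

\begin{theorem}\label{counter}
In each of the following classes there are $v$, a frequency $\alpha$ with $1,\alpha_1,\dots,\alpha_d$ rationally independent, and a phase $x$ such that $Q_T(x)$ has no strong limit:
\begin{enumerate}
\item $d=1$ and $v\in\bigcap_{s<1}C^s(\T)$;
\item any $d\ge2$ and $v\in C^\infty(\T^d)$.
\end{enumerate}
\end{theorem}

The first step towards Theorem \ref{main} needs no smoothness, and shows what survives in general.

\begin{theorem}\label{general}
Let $d\ge1$, $v\in C(\T^d;\R)$ and $x\in\T^d$. If $\psi\in\ell^2_{\ac}(H_x)\oplus\ker g(H_x)$, then $Q_T(y)\psi\to Q(x)\psi$ as $(y,T)\to(x,+\infty)$.
\end{theorem}

\subsection{Applications}
Reducible energies carry only absolutely continuous spectrum. So Theorem \ref{general} gives the strong ballistic transport of \cite{GK}, for all $d$, without the integral condition. The formula $Q=1/(\pi N'(H_x))$ stated there should be read as a formula for $|Q|$: already for $v=0$, the operator $Q=A$ takes both signs.

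Theorem \ref{main} applies to the almost Mathieu operator at all couplings, irrational frequencies and phases. It also shows that a one-frequency $C^s$ operator, $s>1$, with no absolutely continuous spectrum satisfies $\sup_x\|Xe^{-itH_x}\psi\|=o(t)$ for all $\psi\in\operatorname{Dom}X$.

\section{From the Lyapunov exponent to ballistic transport}
In this section $v$ is continuous and $d$ is arbitrary.

\begin{lemma}\label{flux}
Let $E\in\R$ and $0<c<\Phi(E)$. For all large $n$, all $x$, and all solutions of $H_xu=Eu$,
$$
\sum_{k=0}^{n-1}|u(k)|^2\ge cn\,|\jj(U(0))| .
$$
Equivalently, $\sqrt{\det K_n(x,E)}\ge cn$.
\end{lemma}
\begin{proof}
We may assume $\jj=1$. Let $D$ be the sum and $B_k=\sqrt2(\re U(k),\im U(k))$. By \eqref{P},
$$
\|B_{k+1}^{-1}S(x+k\alpha,E+i\e)B_k\|=\|I+i\e B_k^{-1}PB_k\|\le e^{\e|u(k)|^2},
$$
because $\|I+M\|\le e^{\|M\|/2}$ for a nilpotent $2\times2$ matrix $M$. Also $\|B_0\|^2,\|B_n\|^2\le CD$. Hence $\|S_n(x,E+i\e)\|\le CDe^{\e D}$.

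Unique ergodicity, applied to $\log|m_-|$, gives $\|S_n(x,E+i\e)\|\ge e^{n(L(E+i\e)-o(1))}$ uniformly in $x$. Choose $\e$ with $L(E+i\e)>c\e$. The two forms of the lemma agree because $\min_{B\in\SL}\frac12\tr(B^TK_nB)=\sqrt{\det K_n}$.
\end{proof}

\begin{prop}\label{upper}
For all $x$ and $\psi$, $\ \limsup_{(y,T)\to(x,\infty)}\|Q_T(y)\psi\|\le\|g(H_x)\psi\|$.
\end{prop}
\begin{proof}
Let $f>g$ be continuous. Fix $E$ and $g(E)<c'<c<f(E)$. By Lemma \ref{flux} there is $n$ such that $|\jj|\le\frac{c'}n\sum_{k<n}|u(m+k)|^2$ for all solutions, phases and $m$. On $[m,m+n)$, a vector $\phi\in\ell^2$ differs from the solution with the same data at $m-1,m$ by at most $C\sum_{k<n}|((H_y-E)\phi)(m+k)|$. Summing over $m$ gives
$$
|\<\phi,A\phi\>|\le c\|\phi\|^2+C\|(H_y-E)\phi\|^2 .
$$
So $E$ has a neighborhood $I$ with $\|\one_I(H_y)Q_T(y)\one_I(H_y)\|\le\inf_If$ for all $y$ and $T$.

Take a finite continuous partition $\sum\chi_i^2=1$ on the spectrum, subordinate to such neighborhoods. Since $\|[H_y,Q_T(y)]\|\le4/T$, we have $\|[\chi(H_y),Q_T(y)]\|\to0$ uniformly in $y$ for every continuous $\chi$. Therefore
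$$
\|Q_T\psi\|^2=\sum_i\|\one_{I_i}(H_y)Q_T\chi_i(H_y)\psi\|^2+o(1)\le\|f(H_y)\psi\|^2+o(1).
$$
Let $y\to x$, and then $f\downarrow g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Proposition \ref{upper} settles $\ker g(H_x)$. We treat the range of $\UU=\UU_x^+$; for $\UU_x^-$, exchange left and right.

Let $x_k\to x$ and $T_k\to\infty$. It suffices to prove convergence along a subsequence. The operators $M_k(t)=tQ_{tT_k}(x_k)$ are $2$-Lipschitz in $t\in[0,1]$, so we may assume that they converge weakly to some $M(t)$. The limit commutes with $H_x$. Thus $\UU^*M(t)\UU$ is a multiplication operator, and it is at most $tg$ by Proposition \ref{upper}. Let $\bar m(E)$ be the multiplier of $\int_0^1\UU^*M(t)\UU\,dt$. We claim that
\begin{equation}\label{claim}
\bar m\ge g/2\quad\text{almost everywhere on }\ZZ .
\end{equation}
Given this, continuity in $t$ forces $\UU^*M(1)\UU=g$. Then $\<\UU gf,Q_{T_k}(x_k)\UU f\>\to\|gf\|^2$, and Proposition \ref{upper} yields $Q_{T_k}(x_k)\UU f\to\UU gf$.

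By Lemma \ref{cont} and Egorov's theorem, after passing to a subsequence, $\ZZ$ is exhausted up to a null set by sets on which $N$ is absolutely continuous and $U(0;x_k,E)$ converges uniformly and boundedly. Let $\KK$ be a compact subset of one of them. Put $\psi_k(\tau)=e^{-i\tau H_{x_k}}\UU_{x_k}^+\one_\KK$. Then $\psi_k(0)\to\UU\one_\KK$, since the coordinates converge and the norms agree.

The derivative of $\sum_{n\ge0}|\psi_k(\tau,n)|^2$ is the current of $\psi_k(\tau)$ at $0$. By Plancherel's theorem, this current converges in $L^1(d\tau)$ as $k\to\infty$, and its integral is $|\KK|=\|\psi_k\|^2$. Hence
\begin{equation}\label{right}
\lim_{\tau\to+\infty}\sup_k\sum_{n<0}|\psi_k(\tau,n)|^2=0 .
\end{equation}
Plancherel's theorem also gives
\begin{equation}\label{soj}
\int_\R|\psi_k(\tau,n)|^2d\tau=\int_\KK|u(n;x_k,E)|^2dE\le\pi\<\delta_0,\one_\KK(H_{x_k+n\alpha})\delta_0\>.
\end{equation}

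Fix $c,r>0$ and let $h(y)=\max(-r,\min(y,c))$, so that $y\ge h(y)-y^2/r$. For finitely supported $\phi$, \eqref{QT} gives, with $\phi(\tau)=e^{-i\tau H_{x_k}}\phi$,
$$
\<\phi,M_k(t)\phi\>\ge\<\phi(tT_k),h(X/T_k)\phi(tT_k)\>-4\|\phi\|^2/r-o(1).
$$
By density, the same holds for $\phi=\psi_k(0)$. Integrate in $t$. By \eqref{right} the sites $n<0$ do not contribute, and $h(y)=c-(c-y)_+$ for $y\ge0$. Apply \eqref{soj} and unique ergodicity, with continuous majorants of $\one_\KK$. Letting $k\to\infty$ and then $r\to\infty$, we obtain
$$
\int_\KK\bar m\,dE\ge c|\KK|-\tfrac12\pi c^2N(\KK).
$$
Thus $\bar m\ge c-c^2/(2g)$ almost everywhere, for all rational $c>0$. Optimizing in $c$ proves \eqref{claim}.
\end{proof}

\section{Absolute continuity on the set of positive speed}
Let $d=1$ and $v\in C^{1+\gamma}$, $0<\gamma<1$. The continued fraction denominators of $\alpha$ satisfy $q_{j+2}\ge2q_j$ and $q_j\alpha\equiv\beta_j\pmod1$ with $|\beta_j|<1/q_{j+1}$. Every point of $\T$ is within $1/q_j$ of $\{k\alpha:0\le k<q_j\}$. Put
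\begin{equation}\label{xi}
\xi_n(x)=S_n(x)^{-1}\partial_xS_n(x)=-\sum_{k<n}v'(x+k\alpha)S_k(x)^{-1}PS_k(x).
\end{equation}
Then
\begin{equation}\label{coc}
\xi_{k+m}(x)=\xi_m(x)+S_m(x)^{-1}\xi_k(x+m\alpha)S_m(x).
\end{equation}

Given a continuous field of frames $B(x)$, write $\|Y\|_x=\|B(x)^{-1}YB(x)\|$. Let $q$ be a denominator of $\alpha$. We call $E$ \emph{$(q,\e,C_0)$-flat} in the frames $B$ if, for all $x$, $0\le k\le q$ and $|h|\le1/q$,
\begin{itemize}
\item[(F1)] $\|B(x+k\alpha)^{-1}S_k(x)B(x)\|\le1+\e$ and $\|B(x+h)^{-1}B(x)\|\le1+\e$;
\item[(F2)] $\|\xi_k(x)\|_x\le\e q$;
\item[(F3)] $C_0^{-1}q\le B(x)^TK_q(x)B(x)\le C_0q$.
\end{itemize}
No bound on $B$ itself is required.

\subsection{Flatness near every point of $\ZZ$}
Fix $E_0\in\ZZ$ and write $\Phi=\Phi(E_0)$. We need a fixed-energy form of a standard fact of Kotani theory; compare \cite{DS}.

\begin{lemma}\label{L2}
There is a measurable $B_0:\T\to\SL$ with $B_0(x+\alpha)^{-1}S(x,E_0)B_0(x)\in\SO$ almost everywhere and $\int\varphi(B_0)\,dx\le\Phi$.
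\end{lemma}
\begin{proof}
For $z=E_0+i\e$, normalize $U(x)=U_+(0)$ by $\jj=1$. The vector $S(x,z)U(x)$ is a multiple of $U(x+\alpha)$, with current $\tau(x)=1-2\e|U_1(x)|^2$. By \eqref{green} and the bound $|u(0)|\le C(|u(1)|+|u(2)|)$, we have $\tau\ge c>0$. Also $\int\log\tau=-2L(z)$. Hence $\int|U_1|^2\le L(z)/\e\le\Phi$ and $\int|U_2|^2\le\Phi/c$.

The positive matrices $Y_\e=2\re(UU^*)$ have determinant $1$ and are bounded in $L^1$. They satisfy
$$
S(x,E_0)Y_\e(x)S(x,E_0)^T-Y_\e(x+\alpha)=O(\e\|Y_\e(x)\|^2),
$$
and the right side tends to $0$ almost everywhere along a sequence $\e\to0$. By Koml\'os' theorem \cite{Ko}, an $L^1$-bounded sequence has a subsequence whose Ces\`aro means converge almost everywhere. The limit $Y$ is invariant. Convexity gives $\det Y\ge1$, and Fatou's lemma gives $\frac12\int Y_{11}\le\Phi$. Take $B_0=(Y/\sqrt{\det Y})^{1/2}$.
\end{proof}

\begin{prop}\label{flat}
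Let $C_0=2\max(\Phi,1/\Phi)$ and $\Lambda,\e>0$. For every large denominator $q$ there are frames $B$ in which all $E$ with $|E-E_0|\le\Lambda/q$ are $(q,\e,C_0)$-flat.
\end{prop}
\begin{proof}
Put $D_k=S_k(x_*,E_0)B_0(x_*)$ and $P_k=D_k^{-1}PD_k=Jb_kb_k^T$. By Birkhoff's theorem on $\T\times\SO$, we can fix $x_*$ so that
$$
\lim\frac1n\sum_{k<n}\varphi(D_k)\le\Phi,\qquad Y=\lim\frac1n\sum_{k<n}v'(x_*+k\alpha)P_k\ \text{ exists}.
$$
The matrix $\frac1n\sum b_kb_k^T$ has trace at most $2\Phi+o(1)$. By Lemma \ref{flux}, its determinant is at least $\Phi^2-o(1)$. So $\frac1n\sum_{k<n}P_k\to\Phi J$.

Below, $|h|\le3/q$, all indices are at most $3q$, and errors are uniform as $q\to\infty$. Put $Z=(E-E_0)\Phi J-hY$ and $M_k=D_k^{-1}S_k(x_*+h,E)D_0$. Then $M_{k+1}=(I+t_kP_k)M_k$, where $t_k=E-E_0-hv'(x_*+k\alpha)+o(1/q)$. The sequences $M_k$ and $e^{-kZ}$ have bounded total variation, and the partial sums of $I+t_kP_k-e^Z$ are $o(1)$. Summing the increments of $e^{-kZ}M_k$ by parts gives $M_k=e^{kZ}+o(1)$. For $x=x_*+h+k\alpha$, another summation by parts gives
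\begin{gather}
D_{k+m}^{-1}S_m(x,E)D_k=e^{mZ}+o(1),\qquad D_k^{-1}\xi_m(x)D_k=-\int_0^me^{-tZ}Ye^{tZ}dt+o(q),\label{av1}\\
D_k^{-1}JK_q(x,E)D_k=\Phi\int_0^qe^{-tZ}Je^{tZ}dt+o(q).\label{av2}
\end{gather}

Take $E=E_0$ and $x=x_*$. This point has the representation $h=k=0$, and another one with $qh\in[1,3]$ and $k<q$. Comparing determinants in \eqref{av2}, we find $\lambda\in[1,3]$ with $\det\int_0^1e^{t\lambda Y}\cdot J\,dt=1$. An average of points of $\HH$ has determinant greater than $1$ unless the points coincide. Hence $Y=yJ$ for some $y\in\R$, and $e^{tZ}$ is a rotation.

Let $B(x)$ be the frame of $JK_q(x,E_0)/\sqrt{\det K_q(x,E_0)}$. By \eqref{av2}, $B(x)^{-1}D_k$ is within $o(1)$ of $\SO$ for every representation of $x$. Now (F1) and (F3) follow from \eqref{av1} and \eqref{av2}, and $B^{-1}\xi_mB=-myJ+o(q)$.

It remains to show that $y=0$. The loop $x\mapsto B(x+q\alpha)^{-1}S_q(x,E_0)B(x)$ is null-homotopic and stays within $o(1)$ of $\SO$. On each arc of length $1/q$, its angle changes by $-y+o(1)$. Hence $y=0$, which gives (F2).
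\end{proof}

\subsection{From flatness to bounded cocycles}
Renumber the denominators so that $q_0=q$, and put $\kappa_r=\frac1{10}(r+1)^{-2}$.

\begin{prop}\label{local}
There are $\e,C>0$, depending only on $v$ and $C_0$, with the following property. Suppose that $E$ is $(q,\e,C_0)$-flat and
\begin{equation}\label{nonres}
\dist(q_rN(E),\Z)\ge\kappa_r\quad\text{for all }r\ge0 .
\end{equation}
Then $\|B(x+k\alpha)^{-1}S_k(x,E)B(x)\|\le C$ for all $x$ and $k\ge0$.
\end{prop}
\begin{proof}
Put $F_r=S_{q_r}$, $\zeta_{-1}=B\cdot J$, and $s_r=q_r^{-1}\max_{x,\,k\le q_r}\|\xi_k(x)\|_x$. Call a continuous $\zeta:\T\to\HH$ \emph{$(n,\eta)$-invariant} if $d(S_k(x)\cdot\zeta(x),\zeta(x+k\alpha))$ and $d(\zeta(x+h),\zeta(x))$ are at most $\eta$ for $0\le k\le n$ and $|h|\le1/n$.

\emph{Step 1: improving a section.} Suppose that $\zeta$ is $(q_r,\eta)$-invariant, $d(\zeta,\zeta_{-1})\le1$, and $s_r\le\eta\le c\kappa_r^2$. We show that $F_r=\cos\theta_r\,I+\sin\theta_r\,\zeta_r$, where $|\sin\theta_r|\ge\kappa_r$ and $d(\zeta_r,\zeta)\le C\eta/\kappa_r$. We also show that, for all $k\ge0$ and $h$,
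\begin{equation}\label{inv}
d(S_k(x)\cdot\zeta_r(x),\zeta_r(x+k\alpha))\le\frac{Cs_r}{\kappa_r}\frac{k+q_r}{q_{r+1}},\qquad
d(\zeta_r(x+h),\zeta_r(x))\le\frac{Cs_r}{\kappa_r}q_r|h| .
\end{equation}
For $k\le q_r$ and $|h|\le1/q_r$, Gronwall's inequality in $\|\cdot\|_x$ and the cocycle identity give
\begin{equation}\label{gr}
\begin{gathered}
S_k(x)^{-1}S_k(x+h)=I+O(s_rq_r|h|),\\
S_k(x)^{-1}F_r(x+k\alpha)S_k(x)=S_k(x)^{-1}S_k(x+\beta_r)F_r(x).
\end{gathered}
\end{equation}
So $\tr F_r$ has oscillation $O(\eta)$ on $\T$. In the frames of $\zeta$ we have $F_r=R(\vartheta(x))+O(\eta)$ with $\vartheta$ continuous. Hence $\vartheta$ has oscillation $O(\sqrt\eta)$.

The fibered rotation number of $F_r$ is $q_r(1-N(E))/2$ modulo $1$. Therefore $|\sin\vartheta|\ge|\sin\pi q_rN(E)|-C\sqrt\eta\ge\frac32\kappa_r$. Now (E) gives the bounds on $\theta_r$ and $d(\zeta_r,\zeta)$. Applied to \eqref{gr}, it gives \eqref{inv} for $k\le q_r$ and $|h|\le1/q_r$. The triangle inequality gives the rest.

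\emph{Step 2: the induction.} Let $a_r=a_0(r+1)^{-8}$, with $a_0$ small. We prove that $s_r\le a_r$, and that Step 1 applies to $\zeta=\zeta_{r-1}$ with $\eta=Ca_0(r+1)^{-6}$. For $r=0$ this is flatness. Assume it for all indices below $r$.

The distances $d(\zeta_i,\zeta_{i-1})\le Ca_0(i+1)^{-4}$ add up to at most $1$. By \eqref{inv}, $\zeta_{r-1}$ is $(q_r,Ca_0(r+1)^{-6})$-invariant. In particular, the conclusion of the proposition holds for $k\le q_r$. So it only remains to prove $s_r\le a_r$. Cutting into blocks with \eqref{coc}, we get
\begin{equation}\label{blocks}
\|\xi_k(x)\|_x\le Cs_i(k+q_i),\qquad i<r,\quad k\le q_r .
\end{equation}
Thus $s_r\le C\e$. This settles any fixed range $r\le r_0$ once $\e$ is small.

\emph{Step 3: decay for $r>r_0$.} Put $i=\lfloor r/3\rfloor$, $l=\lfloor2r/3\rfloor$, $n=q_l$, $a=a_i$ and $\kappa=\kappa_r$. The denominators grow exponentially. So for $r_0=r_0(a_0,\gamma)$ large, $n/q_r\le a$, and
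$$
q_i|h|+|h|^\gamma\le a^2\quad\text{whenever }|h|\le1/(n\sqrt a).
$$
Let $h$ be in this range. By (F3), $\sum_{k<q_i}\|S_k^{-1}PS_k\|_x\le Cq_i$. So \eqref{xi} and \eqref{gr} give $\|\xi_k(x+h)-\xi_k(x)\|_x\le Cq_ia^2$ for $k\le q_i$. For $k\le n$, \eqref{blocks} gives $S_k(x)^{-1}S_k(x+h)=I+O(\sqrt a)$. Cut $\xi_k$ into blocks of length $q_i$, each of norm $O(aq_i)$. This gives
\begin{equation}\label{mod}
\|\xi_k(x+h)-\xi_k(x)\|_x\le Cna^{3/2},\qquad k\le n .
\end{equation}

Choose $m$ with $q_m\le n\sqrt a<q_{m+1}$. Then $i\le m<l$, $|\beta_m|\le1/(n\sqrt a)$, and $\|\xi_{q_m}\|_x\le Cna^{3/2}$. Expand $\xi_{k+q_m}$ by \eqref{coc} in both orders and use \eqref{mod}. The result is $F_m^{-1}\xi_kF_m-\xi_k=O(na^{3/2})$. Conjugation by $F_m$ fixes $\zeta_m$ and rotates a complementary plane by $2\theta_m$. Hence, with $\omega=na^{3/2}/\kappa$,
$$
\xi_k(x)=c_k(x)\zeta_m(x)+O(\omega),\qquad |c_k|\le Cna,\qquad k\le n .
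$$

By \eqref{inv}, $\zeta_m$ is $(n,C\sqrt a/\kappa)$-invariant. So \eqref{mod} gives $c_k(x+h)=c_k(x)+O(\omega)$ for $|h|\le1/n$. Expanding $\xi_{n+k}$ in both orders gives
$$
c_k(x)+c_n(x+k\alpha)=c_n(x)+c_k(x+\beta_l)+O(\omega).
$$
Together these show that $c_n$ has oscillation $O(\omega)$ on all of $\T$. At a critical point of $\tr F_l$,
$$
0=\tr(F_l\xi_n)=c_n\sin\theta_l\,\tr(\zeta_l\zeta_m)+O(\omega),
$$
and $|\tr(\zeta_l\zeta_m)|\ge2$. Therefore $\|\xi_n\|_x\le C\omega/\kappa$ everywhere. Cutting into blocks of length $n$, we conclude that
$$
s_r\le C(a^{3/2}\kappa^{-2}+an/q_r)\le C\sqrt{a_0}\,a_r\le a_r .\qedhere
$$
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
Fix $x\in\T$ and $E_0\in\ZZ$. Constants may depend on $E_0$, but not on the large denominator $q$. By \eqref{dos} there is $\Lambda$ such that $I=[E_0-\Lambda/q,E_0+\Lambda/q]$ has $N(I)\ge1/q$. We show that
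\begin{equation}\label{frac}
\mu_{x,\ac}(I)\ge c\,\mu_x(I).
\end{equation}

Let $G$ be the set of $E\in I$ satisfying \eqref{nonres}. This condition removes measure at most $4\sum\kappa_r/q<2/(3q)$ from an interval of values of $N$ of length $1/q$. So $N(G)\ge1/(3q)$.

By Propositions \ref{flat} and \ref{local}, the cocycles with $E\in G$ are uniformly bounded in common frames $B$. With (F3), this gives
\begin{equation}\label{gram}
cn\le B(y)^TK_n(y,E)B(y)\le Cn,\qquad y\in\T,\quad E\in G,\quad n\in q\mathbb N .
\end{equation}
Lemma \ref{flux} now gives $\Phi\le C$ on $G$. By \eqref{dos} and a covering argument, $|G|\ge cN(G)\ge c/q$.

Next we argue as in \cite{JL}, but in the frames $B$. Let $c_1$ be a small constant, $E\in G$, $0<\e\le c_1/q$ and $z=E+i\e$. Choose $n\in q\mathbb N$ with $c_1/2\le n\e\le c_1$. By \eqref{P} and \eqref{gram},
$$
S_k(x,z)B(x)=S_k(x,E)B(x)(I+O(c_1)),\qquad k\le n .
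$$
Write $U_\pm(0)=B(x)w_\pm$ with $|w_\pm|=1$. Then \eqref{green} and \eqref{gram} give $\jj(w_+)\ge c$. The same argument on $[-n,0)$ gives $\jj(w_-)\le-c$. It follows that $|\det(w_+,w_-)|\asymp1$ and $|B(x)w_\pm|\asymp\|B(x)\|$. By \eqref{imF},
$$
\im\int\frac{d\mu_x(t)}{t-z}\asymp\|B(x)\|^2 .
$$
Taking $\e=c_1/q$ gives $\mu_x(I)\le C\|B(x)\|^2/q$. Letting $\e\to0$ gives $\mu_{x,\ac}(G)\ge c\|B(x)\|^2/q$. The uncontrolled factor $\|B(x)\|^2$ cancels, and \eqref{frac} follows.

By differentiation of measures, $\mu_{x,\ac}(I)/\mu_x(I)\to0$ at almost every point with respect to the singular part of $\mu_x$. Since \eqref{frac} holds at every $E_0\in\ZZ$, the singular part gives no weight to $\ZZ$. Thus $\ell^2_{\ac}(H_x)=\Ran\one_\ZZ(H_x)$, and Theorem \ref{general} applies to all $x$ and $\psi$. Joint convergence at every $x$ implies that $Q(x)\psi$ is continuous and, by compactness, that the convergence is uniform.\qed

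\section{On exceptional phases: proof of Theorem \ref{counter}}
It suffices to treat $d=1,2$, since $v$ need not depend on further variables. For an integer $\nu\ge2$, let $\|\cdot\|_\nu$ be the norm of $C^{1-1/\nu}$ if $d=1$, and of $C^\nu$ if $d=2$.

\subsection{Periodic approximants}
Let $v\in C^\infty(\T^d)$, and let $\alpha\in\T^d$ have finite order $q_0$. Let $\KK$ be a compact set of positive measure with $|\tr S_{q_0}|<2$ on $\T^d\times\KK$. The frame $B(x,E)$ of the fixed point of $S_{q_0}$ is smooth for $E$ near $\KK$, and
$$
B(x+\alpha,E)^{-1}S(x,E)B(x,E)=R(\theta(x,E))
$$
with $\theta$ smooth and real-valued. Write $\varphi(x,E)=\varphi(B(x,E))$ and $\bar\varphi(E)=\int\varphi\,dx$. Since $|U|^2\ge\jj(U)$, we have $\bar\varphi\ge1/2$. Differentiating in $E$ and taking the $J$-component gives $\int\partial_E\theta\,dx=\bar\varphi$.

Call $(v,\alpha,x_0,\KK)$ \emph{admissible} if, in addition, $\bar\varphi<1$ on $\KK$ and there is $x_*$ with $1/4<\varphi(x_*,\cdot)<1$ on $\KK$. Its \emph{mass} is
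$$
m=\frac1\pi\int_\KK\varphi(x_0,E)\,dE=\|\one_\KK(H_{x_0})\delta_0\|^2 .
$$
By Floquet theory \cite{AsK,DLY}, the periodic operator $H_{x_0}$ has an asymptotic velocity of the form \eqref{Q}. On $\KK$, its inverse speed is the average of $\varphi$ over the orbit of $x_0$. Note that \eqref{Q} has purely imaginary matrix entries.

\begin{prop}\label{step}
There are $c,\lambda_\nu,C_\nu>0$, depending at most on $\nu$, with the following property. Given admissible data and $0<\lambda\le\lambda_\nu$, there are admissible data $(\tilde v,\tilde\alpha,\tilde x_0,\tilde\KK)$ with $\tilde\KK\subset\KK$ and
\begin{equation}\label{gain}
|\tilde\KK|\le(1-c\lambda)|\KK|,\qquad\tilde m\ge(1-C_\nu\lambda^{7/6})m .
\end{equation}
One can make $\|\tilde v-v\|_\nu+|\tilde\alpha-\alpha|+|\tilde x_0-x_0|$ arbitrarily small, and the shortest nonzero $k\in\Z^d$ with $k\cdot\tilde\alpha\in\Z$ arbitrarily long. Instead of \eqref{gain}, one can require that $\tilde m$ be arbitrarily close to $m$ and that the new speed exceed $1$ on $\tilde\KK$.
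\end{prop}

\begin{proof}[Proof of Theorem \ref{counter}]
Start with $v=0$, $\alpha=x_0=0$ and $\KK=[-1,1]$. Here $\varphi=(4-E^2)^{-1/2}$ and $m=1/3$. For $\nu=2,3,\dots$, apply Proposition \ref{step} $n_\nu$ times with $\lambda=1/n_\nu$, and then once in its alternative form. Call the resulting operator $H^\nu$, its asymptotic velocity $Q^\nu$, and its energy set $\KK_\nu$.

If $n_\nu$ grows fast enough, all masses exceed $1/4$, while $\KK_\infty=\bigcap\KK_\nu$ has measure zero. Choose $T_\nu\ge\nu$ so that the mean velocity of $H^\nu$ at time $T_\nu$ is within $1/\nu$ of $Q^\nu$ on $\delta_0$. Make all later changes small enough that the data converge to $(v,\alpha,x)$ of the required class, with $1,\alpha_1,\dots,\alpha_d$ rationally independent, and $\|Q_{T_\nu}(x)\delta_0-Q^\nu\delta_0\|\le2/\nu$.

Suppose that $Q_T(x)\to Q$ strongly. Then $Q^\nu\delta_0\to Q\delta_0$, so $Q\delta_0$ is purely imaginary. Also $H^\nu\to H_x$ strongly, and $\|\one_{\KK_\nu}(H^\nu)Q^\nu\delta_0\|^2\ge1/4$. The sets $\KK_\nu$ are closed and nested, so weak convergence of spectral measures gives $\psi:=\one_{\KK_\infty}(H_x)Q\delta_0\ne0$. The vector $\psi$ is purely imaginary.

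On the other hand, the singular spectrum of $H_x$ is simple, by the theorem of Kac and Gilbert \cite{Si05}. The self-adjoint operator $Q$ commutes with $H_x$, so on $\Ran\one_{\KK_\infty}(H_x)$ it is a real function of $H_x$. Hence $\psi$ is real, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
Assume $x_0=0$. We fix a small $\delta>0$, depending on the data and $\lambda$, and then let $\e\to0$. Constants $C_\nu$ depend only on $\nu$. Other implied constants may depend on the data, $\lambda$ and $\delta$.

\emph{Step 1: the frequency.} By a measure estimate, there is $\alpha^*$ within $\e$ of $\alpha$ with $\dist(k\cdot\alpha^*,\Z)\ge2\e^5$ for $0<|k|\le1/\e$. Take a prime $q_1\asymp\e^{-100}$. If $d=2$, take a prime $q_2\asymp q_1^\nu$; if $d=1$, put $q_2=1$. Let $\beta$ have coordinates $p_i/q_i$ in lowest terms, within $1/q_i$ of $\alpha_i^*$. It generates a group $\Gamma$ of order $q=q_1q_2$.

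If $p_1\tilde q\equiv-1\pmod{q_1}$ and $q_2\mid\tilde q$, then $\tilde\alpha=\beta+e_1/(q_1\tilde q)$ has order $\tilde q$. Choose such a $\tilde q=qa\ell$, with real $a$ and $\ell$ as follows:
$$
a=q^{4\nu},\ \ \ell\asymp q^{1/(10\nu)}\quad(d=1);\qquad a\asymp q^{4\nu},\ \ \ell=1\quad(d=2).
$$
Then $\dist(k\cdot\tilde\alpha,\Z)\ge\e^5$ for $0<|k|\le1/\e$. Fix $M=M(\nu)$ with $\e^M\le\tilde q^{-2}$.

\emph{Step 2: a normal form.} Over $\tilde\alpha$, the cocycle in the frames $B$ is a rotation times $e^X$, where $X\in\pp$ is $O(\e)$ in every $C^r$ norm. The equation
$$
Y(x+\alpha)R(2\theta(x))-Y(x)=X(x)
$$
has a smooth solution of the same order. Indeed, the $q_0$-th power of this weighted shift is multiplication by a rotation that is nowhere $I$. Conjugating by $e^Y$ gains a factor $\e$. After $M$ such steps the cocycle is $R(\theta+O(\e))+O(\e^M)$.

Now remove the Fourier modes $0<|k|\le1/\e$ of the angle by a rotation-valued conjugacy. We obtain $B^*(x,E)$ with
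$$
B^*(x+\tilde\alpha,E)^{-1}S(x,E)B^*(x,E)=R(\omega(E))+O(\e^M),\qquad\omega'=\bar\varphi+O(\e).
$$
Here $B^{-1}B^*$ is within $O(\e)$ of $\SO$. The first derivatives of $B^*$ are $O(\e^{-5})$, and all derivatives of $\omega$ and $\varphi(B^*)$ are bounded.

The alternative form of the proposition follows at once. Keep $v$, and discard the energies with $\tilde q\omega(E)$ in a small fixed neighborhood of $\pi\Z$. On the rest, the new frames are within $o(1)$ of the old ones, and the orbit averages of $\varphi$ tend to $\bar\varphi<1$.

\emph{Step 3: the perturbation.} Write $x=\gamma+z$ with $\gamma\in\Gamma$ and $q_iz_i\in[-\frac12,\frac12)$, and put $u=\ell q_1z_1$. Along an orbit, $u$ advances by $1/(qa)$ per step and runs through its range once per period. Meanwhile $\gamma$ advances by $\beta$.

Fix $f\in C_c^\infty(-\frac12,\frac12)$ with $f(u)=u$ for $|u|\le\frac25$. Fix $\chi\in C_c^\infty(-\frac19,\frac19)$ with $0\le\chi\le\chi(0)=1$. Define indices $k$, amplitudes $t_k$ and a thin set $\Omega$ by
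$$
\begin{array}{llll}
d=1:&|k|\le\delta\ell/2,&t_k=\lambda\chi(k/(\delta\ell)),&\Omega=\{|q_1z_1|\le\delta\};\\
d=2:&k=0,&t_0=\lambda\chi(q_2z_2/\delta),&\Omega=\{|q_2z_2|\le\delta\}.
\end{array}
$$

Let $\gamma_*\in\Gamma$ be nearest to $x_*$, and let $\Theta_0(E)\notin\pi\Z$ be the rotation angle of the old monodromy at $x_*$. Put
$$
w(y)=\sum_jw_jy^j=\Big(1-\frac1n\sum_{i<n}y^i\Big)^M,
$$
with $n$ fixed and so large that $\frac12\le|w(e^{2i\Theta_0})|\le2$ on $\KK$. This polynomial vanishes to order $M$ at $1$, and $\sum|w_j|\le2^M$. Set $\tilde v=v-V-W$, where
$$
V=\frac1q\sum_kf(u-k),\quad W(x)=\sum_jw_jW_0(x-jq_0\tilde\alpha),\quad W_0=\frac{\one_{\gamma=\gamma_*}}{\sqrt a}\sum_kt_k\chi(u-k).
$$
These functions are smooth, and $\|W\|_\nu=o(1)$ by the choice of $a$. For $d=1$ we have $\|V\|_\nu=O(q^{-1/\nu}\ell)$, and for $d=2$ we have $\|V\|_\nu=O(q_1^\nu/q)$. Both tend to $0$.

Conjugate by $\hat B(x)=B^*(x,E+V(x))$. The new one-step matrices become
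\begin{equation}\label{ideal}
R\big(\omega(E+V(x))\big)\big(I+W(x)\hat B(x)^{-1}P\hat B(x)\big),
\end{equation}
up to errors whose sum over a period is $O(\tilde q\e^M+\e^{-5}\ell/q)=o(1)$. On the energies that we keep, the partial products of \eqref{ideal} within a period will be bounded. So these errors contribute $o(1)$, and we work with \eqref{ideal}.

\emph{Step 4: one block.} The $k$-th block is the stretch of the orbit with $|u-k|<1/2$. Replace $u$ by $u-k$ there. The rotation angles in the block add up to $\Theta+O(1/q)$, where
$$
\Theta(E)=qa\int_{-1/2}^{1/2}\omega(E+f(u)/q)\,du .
$$
The visits to $\gamma=\gamma_*$ occur every $q$ steps, at points $u=(n+\sigma)/a$ with a fixed $\sigma\in[0,1)$. For $|u|\le1/3$, the product from one visit to the next is
\begin{equation}\label{cell}
R(\vartheta(u))\prod_j\big(I+a^{-1/2}t_k\chi(u)w_jP_j\big),\qquad\vartheta(u)=\sum_{i<q}\omega\Big(E+\frac1q\Big(u+\frac i{qa}\Big)\Big).
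\end{equation}
Here $P_j$ is $(\hat B^{-1}P\hat B)(x+jq_0\tilde\alpha)$, conjugated by the intervening rotations. We have $\vartheta(u)=q\omega(E)+\bar\varphi u+o(1)$ in $C^2$. The matrices $P_j$ have the following properties.
\begin{itemize}
\item $\|P_j\|\le2$. As a function of $u$, $P_j$ is within $O(\e^{95})$ in $C^1$ of its value at $x=\gamma_*$.
\item The $J$-component of $\sum w_jP_j$ is $O(\e^M)$ in $C^1$. Indeed, by \eqref{P} it is an $M$-th order difference of $\varphi(B^*)$ with step $O(\e)$.
\item The $\pp$-component of $\sum w_jP_j$ has norm $\varphi(x_*,E)|w(e^{2i\Theta_0})|+o(1)$. Indeed, over $jq_0$ steps the transfer matrix tends to the $j$-th power of the old monodromy.
\end{itemize}

By polar decomposition, \eqref{cell} has the form treated in Lemma \ref{LZ}, with $C_\nu\lambda$ in place of $\lambda$. So partial products in the block are bounded, and the product over the block is $R(\phi)e^Z$, where $Z\in\pp$ and
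\begin{equation}\label{block}
|\phi-\Theta(E)|\le\eta,\qquad\big|\|Z\|-t_kb(E)\big|\le\eta,\qquad\eta:=C_\nu\lambda^{4/3}.
\end{equation}
Here
$$
b(E)=\sqrt{\pi/\bar\varphi}\ \varphi(x_*,E)\,|w(e^{2i\Theta_0})|\sum_{l\in\Z}\chi\Big(\frac{\pi l-q\omega(E)}{\bar\varphi}\Big).
$$
The factor in front of the sum lies between two absolute positive constants. The trace of the block is $2\cos\phi\cosh\|Z\|$. Hence all blocks are elliptic, uniformly in $\e$, on
$$
\KK'=\{E\in\KK:\dist(\Theta(E),\pi\Z)\ge\lambda b(E)+3\eta\}.
$$

\emph{Step 5: the whole period.} Let $x^\circ=-e_1/(2\ell q_1)$. This point tends to $0$ and is the start of a block with amplitude $\lambda$. We find a compact $\tilde\KK\subset\KK'$, with $|\KK'\setminus\tilde\KK|$ as small as we like, on which the new monodromy is elliptic for all $x$. Its fixed point, seen through $\hat B$, will be
\begin{itemize}
\item[(i)] within $o(1)$ of $J$ outside $\Omega$, and at a distance from $J$ bounded independently of $\delta$ and $\e$ in $\Omega$;
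\item[(ii)] within $o(1)$, at $x^\circ$, of the fixed point of the block starting there.
\end{itemize}

For $d=2$, a period consists of a single block, and $W=0$ on orbits outside $\Omega$. So we take $\tilde\KK=\KK'$.

For $d=1$, the number $a$ is an integer, so $\sigma$ is the same for all blocks in a period. Let $F(t)=R(\Theta)\MM(t)$, where $\MM(t)$ is the matrix of Lemma \ref{LZ} for $\sigma=0$, amplitude $t$, and $P_j$ frozen at $\gamma_*$. By part (c) of that lemma, the $k$-th block is within $O(\e^{40})$ of $F(t_k)$, after conjugation by a rotation independent of $k$. Note that $\ell\e^{40}\to0$. By part (a) and Cauchy's estimate, $F'$ and $F''$ are $O(\Lambda)$ on $[0,\lambda]$, where $\Lambda=a^{C_\nu\lambda^2}$. Choose $\lambda_\nu$ so small that $\Lambda^2/\ell\to0$.

Let $D_k$ be the frame of the fixed point of $F(t_k)$. It equals $I$ at both ends of the range of $k$. We have $D_{k+1}^{-1}F(t_k)D_k=R(\phi_k)e^{X_k}$ with $X_k\in\pp$ and $\sin\phi_k$ bounded away from $0$. Moreover, $X_k$ and $\phi_{k+1}-\phi_k$ are $O(\Lambda/\ell)$, and $X_{k+1}-X_k=O(\Lambda^2/\ell^2)$. Conjugating by $e^{Y_k}$, with $Y_k=X_k(R(2\phi_k)-I)^{-1}$, turns each factor into a rotation plus $O(\Lambda^2/\ell^2)$. So the partial products are bounded and carry $J$ to within $o(1)$ of $D_k\cdot J$.

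Thus the monodromy based outside $\Omega$ is within $o(1)$ of a rotation. The angles in \eqref{ideal}, summed over a period, form a Riemann sum that is independent of $x$ up to $O(\ell/q)$. Hence the trace of the monodromy is independent of $x$ up to $o(1)$.

It remains to discard the $E\in\KK'$ for which the monodromy at one fixed phase outside $\Omega$ is within $\kappa$ of $\pm I$. The argument of $S_{\tilde q}e_1$ is monotone in $E$, with total variation $O(\tilde q)$. Its derivative has modulus $\<e_1,K_{\tilde q}e_1\>/|S_{\tilde q}e_1|^2$, which is $\gtrsim\tilde q$ on $\KK'$. So the discarded set has measure $O(\kappa)$. For any fixed small $\kappa$, (i) and (ii) hold on the remaining set.

In both cases, (i) shows that the new data are admissible if $\delta$ is small. The new $x_*$ is a nearby point outside $\Omega$.

\emph{Step 6: measure and mass.} The derivatives of $q\omega(E)$ and $\Theta(E)$ are $q(\bar\varphi+o(1))$ and $qa(\bar\varphi+o(1))$. So, as $\e\to0$, these two angles become uniformly distributed modulo $\pi$, independent of each other and of $E$. The mean of $b$ is bounded below by an absolute constant. This gives the first inequality in \eqref{gain}.

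Let $\tau=\|Z\|$. The $J$-component of the fixed point of $R(\phi)e^Z$ is
$$
\Psi_\tau(\phi)=\frac{\cosh\tau\,|\sin\phi|}{\sqrt{1-\cosh^2\tau\cos^2\phi}}=\Big|\frac d{d\phi}\arcsin(\cosh\tau\cos\phi)\Big| .
$$
It increases with $\tau$ and decreases with $\dist(\phi,\pi\Z)$.

Consider the phases $x^\circ+jq_0\tilde\alpha$, $0\le j<j_0$, with $j_0$ large and fixed. They all tend to $0$. Up to $o(1)$, the new fixed points there are the images of the one at $x^\circ$ under powers of the old elliptic monodromy. Now $\varphi$ is a linear function of $\zeta=BB^TJ$, and averaging over $j$ removes the $\pp$-component up to $O(1/j_0)$. So for one of these phases, taken as $\tilde x_0$,
$$
\tilde m\ge\frac1\pi\int_{\tilde\KK}\varphi(0,E)\Psi_\tau(\phi)\,dE-O(1/j_0)-o(1),
$$
where $\phi$ and $\tau$ obey \eqref{block} with $t_k=\lambda$.

Put $\tau_-=(\lambda b-\eta)_+$. By \eqref{block}, $\one_{\KK'}\Psi_\tau(\phi)$ is bounded below by a function of $(b,\Theta)$ whose mean over $\Theta$ is at least
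$$
\frac2\pi\int_{\lambda b+4\eta}^{\pi/2}\Psi_{\tau_-}(\phi)\,d\phi=\frac2\pi\arcsin\big(\cosh\tau_-\cos(\lambda b+4\eta)\big)\ge1-C_\nu\lambda^{7/6}.
$$
Taking $|\KK'\setminus\tilde\KK|$, $1/j_0$ and then $\e$ small proves the second inequality in \eqref{gain}.\qed

\section{Appendix}
We prove the discrete Landau--Zener estimate used above. Let $\vartheta\in C^2[-\frac13,\frac13]$ be real, with $\frac13\le\vartheta'\le2$ and $|\vartheta''|\le1$. Let $p$ be $\pp$-valued and $r$ scalar, both possibly complex and supported in $[-\frac19,\frac19]$. Assume $\|p\|_{C^1}\le\lambda$ and $\|r\|_{C^1}\le\lambda^2$, with $\lambda$ small. For $\sigma\in[0,1)$, $u_n=(n+\sigma)/a$ and $|n|\le a/3-1$, put
$$
\MM=R\Big(-\sum_n\vartheta(u_n)\Big)\prod_nR\big(\vartheta(u_n)+r(u_n)/a\big)\exp\big(p(u_n)/\sqrt a\big),
$$
with later factors on the left. There is at most one $u_*$ with $\vartheta(u_*)\in\pi\Z$. Put $\tau_*=\sqrt{\pi/\vartheta'(u_*)}\,\|p(u_*)\|$, or $\tau_*=0$ if there is none.

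\begin{lemma}\label{LZ}
For $a\ge a(\lambda)$, the following hold with absolute constants.
\begin{itemize}
\item[(a)] All partial products are $O(a^{C\lambda^2})$. If $p$ and $r$ are real, they are $O(1)$.
\item[(b)] If $p$ and $r$ are real, then $\MM=R(\phi)e^Z$ with $Z\in\pp$, $\phi=O(\lambda^{4/3})$ and $\|Z\|=\tau_*+O(\lambda^{4/3})$.
\item[(c)] Let $p,r,\tilde p,\tilde r$ be real and as above, with $\|p-\tilde p\|_\infty+\|r-\tilde r\|_\infty\le\eta$, where $a^{-1/2}\le\eta\le1$. Let $\tilde\MM$ correspond to $\tilde p$, $\tilde r$ and $\sigma=0$. Then $\MM=R(-\psi)\tilde\MM R(\psi)+O(\sqrt\eta\log a)$, with $\psi$ independent of $p,r,\tilde p,\tilde r$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume $|u_*|\le2/9$. Otherwise $|\sin\vartheta|\ge c$ on the support of $p$, and the argument below applies with no inner range. Given $1\le\varrho\le a^{1/4}$, call $n$ \emph{inner} if $|n-au_*|\le\varrho\sqrt a$, and \emph{outer} otherwise.

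For outer $n$ put $X_n=p(u_n)/\sqrt a$ and $Y_n=X_n(R(2\vartheta(u_n))-I)^{-1}$. Then $\|Y_n\|\le C\lambda\sqrt a/|n-au_*|$, and the total variation of $Y_n$ is $O(\lambda/\varrho)$. We have
$$
e^{-X_n-Y_n}e^{X_n}e^{Y_n}=I+\tfrac12[X_n,Y_n]+O(\|X_n\|\|Y_n\|^2),\qquad[X_n,Y_n]=-X_n^2\cot\vartheta(u_n)\,J,
$$
where $X_n^2$ is a scalar. So conjugation by $e^{Y_n}$ turns the outer factors into rotations by the angles
\begin{equation}\label{angles}
\vartheta(u_n)+\frac{r(u_n)}a-\frac{p(u_n)^2\cot\vartheta(u_n)}{2a},
\end{equation}
with errors of total size $O(\lambda/\varrho)$. The last two terms of \eqref{angles} have absolute sum $O(\lambda^2\log a)$, and they are real when $p$ and $r$ are. Taking $\varrho=1$ proves (a).

For (b), note that $p^2\cot\vartheta=c_*/(u-u_*)+O(\lambda^2)$ with $c_*=O(\lambda^2)$. So the signed sum of the last two terms of \eqref{angles} over both outer ranges is $O(\lambda^2)$. Expanded to first order, the inner product is the unperturbed rotation times
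$$
I+a^{-1/2}\sum_np(u_n)R\Big(2\sum_{m<n}\vartheta(u_m)\Big)+O(\lambda^2\varrho^2),
$$
with sums over inner indices. The middle term lies in $\pp$. For fixed $\varrho$, as $a\to\infty$, its norm is
$$
\|p(u_*)\|\,\Big|\int_{-\varrho}^{\varrho}e^{i\vartheta'(u_*)y^2}dy\Big|+o(1)=\tau_*+O(\lambda/\varrho).
$$
Take $\varrho=\lambda^{-1/3}$ and use the polar decomposition.

For (c), take $\varrho=\eta^{-1/2}$. By (a), the two inner products differ by $O(\varrho\eta+\varrho/\sqrt a)=O(\sqrt\eta)$. On each outer range, the sums of the last two terms of \eqref{angles} differ by $O(\eta\log a)$. The inner sums of $\vartheta$ differ by $O(\varrho/\sqrt a)$. So (c) holds with $\psi=\sum(\vartheta(u_n)-\vartheta(n/a))$, summed over the first outer range.
\end{proof}

\end{document}
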